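\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{setting}[lemma]{Setting}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The equilibrium phase of high-dimensional\\ Lotka--Volterra equations with\\ independent random interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\let\thefootnote\relax
\footnotetext{\emph{Key words and phrases:} random Lotka--Volterra equations, dynamical mean field theory, phase transition, locally monotone, tamed Euler-type approximation}
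\footnotetext{\emph{AMS 2020 subject classification:} 60K35, 92D40, 60B20, 65L70}}

\begin{abstract}
For Lotka--Volterra equations with $d$ species and i.i.d.\ interaction coefficients of mean $\mu/d$ and variance $\sigma^2/d$, dynamical mean field theory predicts a transition at $\sigma=\sqrt2$ from relaxation to persistent fluctuations. The classical stability argument stops at $\sigma=1/\sqrt2$. In this article we derive the mean field equation and determine all pairs $(\sigma,\mu)$ for which the system relaxes in the limit $d\to\infty$ followed by $t\to\infty$. The answer is the predicted one. The finite systems are linked to their limit by an error bound for tamed Euler-type approximations which is uniform in the dimension.
\end{abstract}

\section{Introduction}

Lotka--Volterra equations with many species and random interactions are a standard model of large ecosystems; see, e.g., the survey \cite{survey}. The basic question, which goes back to May \cite{May}, is how strong the interactions may be before the community no longer settles at an equilibrium. Physicists have answered it with the cavity method and dynamical mean field theory; see \cite{OD,Bunin,Galla,RBBC}. For independent coefficients of variance $\sigma^2/d$ they find a phase with a unique attracting equilibrium, which ends at $\sigma=\sqrt2$ or at a curve where the abundances diverge. Beyond $\sigma=\sqrt2$ they find endless fluctuations; see, e.g., \cite{AB}. These arguments are not rigorous. They derive the mean field equation formally and locate the transition by linearization.

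The rigorous results known to us are of two kinds. The first kind rests on the Lyapunov function of Volterra and Goh \cite{Goh,TA}. It gives global stability for $\sigma<1/\sqrt2$, where the symmetric part of the interaction matrix is dominated by self-regulation; see \cite{CMN}. Under conditions of this type the equilibrium has been described by approximate message passing; see \cite{AHMN,GHN}. The second kind justifies dynamical mean field equations for other models, with confined variables (e.g., \cite{BAG}) or globally Lipschitz nonlinearities (e.g., \cite{CCM}). However, the Lotka--Volterra vector field is quadratic and its solutions can explode. We know of no earlier proof of the mean field equation for this model, of relaxation up to $\sqrt2$, or of its failure beyond $\sqrt2$.

In this article we prove these three statements. Our starting point is the work \cite{HN} of Hutzenthaler and Nguyen on PDEs with locally monotone coefficients. Building on \cite{HJ}, they bound the error of a tamed Euler-type scheme by means of local monotonicity and exponential moments, and they choose the Lyapunov functions so that the constants in the exponent do not grow with the dimension. They use such bounds to estimate computational cost. We use a bound of this kind to interchange the limit of infinitely many species with the limit of vanishing step size. Their estimate cannot be applied as it stands: in the Lotka--Volterra example \cite[Example~3.3]{HN} it grows exponentially in $\sum_ix_i^2$, which is of order $d$ here. We therefore tame each coordinate separately and measure errors in relative entropy. The outcome is the following theorem.

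\begin{theorem}\label{thm:intro}
Use the notation in Subsection~\ref{sec:notation}, let $\sigma\in(0,\infty)$, $\mu\in\R$, $c\in[1,\infty)$, let $G_{ij}$, $i,j\in\N$, be i.i.d.\ sub-Gaussian random variables with mean $0$ and variance $1$, let $\xi_i$, $i\in\N$, be i.i.d.\ $[1/c,c]$-valued random variables which are independent of $(G_{ij})$, for every $d\in\N$ let $X^d\colon[0,\tau_d)\to(0,\infty)^d$ be the maximal solution of
\begin{equation}\label{eq:LV}
\tfrac{d}{dt}X^d_{t,i}=X^d_{t,i}\Bigl[1-X^d_{t,i}+\sum_{j=1}^d\Bigl(\frac{\mu}{d}+\frac{\sigma G_{ij}}{\sqrt d}\Bigr)X^d_{t,j}\Bigr],\qquad X^d_{0,i}=\xi_i,\qquad 1\le i\le d,
\end{equation}
let $Z$ be standard normal, and let $\Delta,w\in\R$ be the unique numbers with
\begin{equation}\label{eq:Delta}
\sigma^2\,\E\bigl[((\Delta+Z)^+)^2\bigr]=1\qquad\text{and}\qquad w=\E[(\Delta+Z)^+].
\end{equation}
Then the following two statements are equivalent.
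\begin{enumerate}[(i)]
\item\label{it:par} It holds that $\sigma\le\sqrt2$ and $\mu<\Delta/w$.
\item\label{it:rel} For every $T>0$ there is $M\in\R$ such that w.h.p.\ $\tau_d>T$ and $\sup_{t\le T}\|X^d_t\|_1\le M$, and for every $\varepsilon>0$ there is $t_0$ such that for all $s,t\ge t_0$ w.h.p.\ $\|X^d_t-X^d_s\|_1\le\varepsilon$.
\end{enumerate}
If they hold, then for every $\varepsilon>0$ there are $t_0$ and random vectors $V^d\in\R^d$, $d\in\N$, which depend on the matrix $(G_{ij})$ but not on the initial values or their law, such that for all $t\ge t_0$ and all $1$-Lipschitz functions $\psi\colon\R\to\R$ w.h.p.
\begin{equation}\label{eq:limit}
\|X^d_t-V^d\|_1\le\varepsilon\qquad\text{and}\qquad
\biggl|\frac1d\sum_{i=1}^d\psi(X^d_{t,i})-\E\Bigl[\psi\Bigl(\frac{(\Delta+Z)^+}{\Delta-\mu w}\Bigr)\Bigr]\biggr|\le\varepsilon .
\end{equation}
\end{theorem}

We deduce Theorem~\ref{thm:intro} from Theorem~\ref{thm:mf} and Propositions~\ref{prop:conv} and~\ref{prop:nonconv} below. Some comments on its statement are in order. Item~\eqref{it:par} is the predicted equilibrium phase, together with its boundary $\sigma=\sqrt2$, $\mu<0$. In particular, for competitive communities ($\mu<0$) relaxation occurs if and only if $\sigma\le\sqrt2$. By \eqref{eq:limit} the final state forgets the initial values, and the abundances follow the predicted truncated Gaussian law. For $\sigma>\sqrt2$ and strong competition the abundances stay bounded on average but keep moving; see Example~\ref{ex}.

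As in dynamical mean field theory, $d$ tends to infinity before $t$ does. The results in \cite{CMN,AHMN,GHN} concern the opposite order, about which we make no claim. We also do not treat correlations between $G_{ij}$ and $G_{ji}$, or immigration.

The proof has four steps:
\begin{enumerate}[(a)]
\item we show that \eqref{eq:LV} is locally monotone in relative entropy, with a constant which involves only the mean abundance;
\item we compute the limit $d\to\infty$ of finitely many steps of a tamed scheme and then remove the discretization uniformly in $d$;
\item we write the limit as a Lotka--Volterra equation on a probability space, in which the matrix is replaced by an isometry with Gaussian values;
\item we prove a Gaussian inequality which makes the Volterra--Goh function decrease for this equation up to $\sigma=\sqrt2$, although the symmetric part of the matrix is too large.
\end{enumerate}
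Passing through a time discretization as in (b) is the strategy of \cite{CCM} for Lipschitz problems. The view of a large random matrix as an operator on random variables in (c) is in the spirit of \cite{YL}.

Section~\ref{sec:approx} contains the error bound and constructs the limit dynamics. Section~\ref{sec:mf} proves convergence as $d\to\infty$. Section~\ref{sec:long} treats the limit $t\to\infty$.

\subsection{Notation}\label{sec:notation}
For $a\in\R$ let $a^\pm=\max\{\pm a,0\}$ and $[a]_n=\max\{-n,\min\{a,n\}\}$. For functions $u,v$ on a probability space $(S,\mathcal S,\nu)$ let $\av{v}=\int v\,d\nu$ and $\av{u,v}=\av{uv}$, let $\|v\|_p$ be the norm in $L^p(\nu)$, and let $\|v\|=\|v\|_2$. Vectors in $\R^d$ are regarded as functions on $\{1,\dots,d\}$ with the uniform distribution, so that $\|v\|_1=\frac1d\sum_i|v_i|$. The abbreviation w.h.p.\ means ``with probability tending to $1$ as $d\to\infty$''. For $a>0$, $a'\ge0$ let
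\[
D(a,a')=\int_{a'}^{a}\frac{s-a'}{s}\,ds=a-a'-a'\ln\frac{a}{a'},\qquad\text{where }D(a,0)=a .
\]
The integral formula and the inequality $\ln s\le\ln2+s/2-1$ give
\begin{equation}\label{eq:D}
(a-a')^2\le2\max\{a,a'\}D(a,a')\qquad\text{and}\qquad a\le2D(a,a')+2a'.
\end{equation}

\section{Approximation theory for Lotka--Volterra equations on probability spaces}\label{sec:approx}

\subsection{Strong error estimates for tamed Euler-type approximations}
The following setting covers both the systems \eqref{eq:LV} and their limit. Its main hypothesis, \eqref{eq:sparse}, says that a small group of species cannot overcome self-regulation.

\begin{setting}\label{set:gen}
Let $(S,\mathcal S,\nu)$ be a probability space with separable $L^2(\nu)$, let $b,c\in[1,\infty)$, $\delta\in(0,1)$, let $\xi\colon S\to[1/c,c]$ be measurable, let $B$ be a linear operator on $L^2(\nu)$ of norm at most $b$, and assume for all $v\in L^2(\nu)$ with $\nu(v\ne0)\le\delta$ that
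\begin{equation}\label{eq:sparse}
\av{v,Bv}\le\tfrac14\|v\|^2 .
\end{equation}
Call a measurable $x\colon[0,T]\times S\to(0,\infty)$ a \emph{trajectory with defect} $\rho\colon[0,T]\times S\to\R$ if $\rho$ is measurable, $\sup_t(\|x_t\|+\|\rho_t\|)<\infty$, and $\nu$-a.e.\ for all $t\in[0,T]$
\begin{equation}\label{eq:traj}
\ln x_t=\ln\xi+\int_0^t(1-x_s+Bx_s+\rho_s)\,ds,
\end{equation}
where a jointly measurable version of $(Bx_s)$ is used. Call $x$ a \emph{solution} if $\rho=0$. For every integer $n\ge c$ let $h_n=e^{-n^2}$, let $\lfloor t\rfloor_n$ be the largest element of $h_n\N_0\cap[0,t]$, let $y^n\colon[0,\infty)\times S\to(0,\infty)$ be continuous in time and satisfy between grid points that
\begin{equation}\label{eq:scheme}
y^n_0=\xi,\qquad \partial_ty^n_t=y^n_t\bigl(1-y^n_t+[By^n_{\lfloor t\rfloor_n}]_n\bigr),
\end{equation}
and let
\[
r_n(T)=\max_{t\le T}\bigl\|(|By^n_{\lfloor t\rfloor_n}|-n)^+\bigr\|+2b(n+1)^2h_n .
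\]
\end{setting}

A solution on a half-open interval is a function whose restrictions to the intervals $[0,T]$ are solutions. One step of \eqref{eq:scheme} consists of one application of $B$ and an explicitly solvable logistic equation at each point of $S$. Comparison with constants gives
\begin{equation}\label{eq:ybounds}
0<y^n_t\le n+1,\qquad|\partial_ty^n_t|\le2(n+1)^2,\qquad\partial_t\ln y^n_t\le n+1 .
\end{equation}
Hence $y^n$ is a trajectory with defect $\rho^n_t=[By^n_{\lfloor t\rfloor_n}]_n-By^n_t$, and $\sup_{t\le T}\|\rho^n_t\|\le r_n(T)$.

\begin{lemma}[Local monotonicity]\label{lem:mono}
Assume Setting~\ref{set:gen} and let $x,y\in L^2(\nu)$ be positive. Then
\[
\av{x-y,B(x-y)}\le\tfrac12\|x-y\|^2+8b^2\delta^{-1}\av{x+y}\av{D(x,y)} .
\]
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:mono}]
Let $R=\av{x+y}/\delta$, $v=x-y$, $v'=v\1_{\{\max\{x,y\}>R\}}$, and $v''=v-v'$. Markov's inequality shows that $\nu(v'\neq0)\le\delta$. This and \eqref{eq:sparse} imply that
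\[
\av{v,Bv}=\av{v',Bv'}+\av{v'',Bv}+\av{v',Bv''}\le\tfrac14\|v\|^2+2b\|v\|\|v''\|\le\tfrac12\|v\|^2+4b^2\|v''\|^2 .
\]
Finally, \eqref{eq:D} gives $\|v''\|^2\le2R\av{D(x,y)}$.
\end{proof}

The next lemma is our counterpart of \cite[Lemma~2.4]{HN}. The space $S$ does not enter its constants.

\begin{lemma}[Strong error]\label{lem:err}
Assume Setting~\ref{set:gen}, let $T,M,r>0$, $n\in\N\cap[c,\infty)$, let $x$ be a trajectory on $[0,T]$ with defect $\rho$, and assume that $\sup_{t\le T}\av{y^n_t}\le M$, $\sup_{t\le T}\|\rho_t\|\le r$, $r_n(T)\le r$, and
\[
\varepsilon:=2Tr^2\exp\Bigl(\bigl(n+1+8b^2\delta^{-1}(3M+2)\bigr)T\Bigr)<1 .
\]
Then $\sup_{t\le T}\|x_t-y^n_t\|_1^2\le(6M+4)\varepsilon$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:err}]
Write $y=y^n$ and $H_t=\av{D(x_t,y_t)}$. The function $H$ is bounded on $[0,T]$ because $D(x,y)\le x+y|\ln x-\ln y|$. The chain rule shows that
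\[
\partial_tD(x,y)=(x-y)(\partial_t\ln x-\partial_t\ln y)+D(x,y)\,\partial_t\ln y,
\]
and \eqref{eq:traj} shows that $\partial_t\ln x-\partial_t\ln y=(B-1)(x-y)+\rho-\rho^n$. Moreover, $\av{x-y,\rho-\rho^n}\le\frac12\|x-y\|^2+2r^2$, and \eqref{eq:D} gives $\av{x_t+y_t}\le3M+2H_t$. These facts, \eqref{eq:ybounds}, and Lemma~\ref{lem:mono} imply for all $t\le T$ that
\[
H_t\le\Lambda_t:=2Tr^2+\int_0^t\bigl(n+1+8b^2\delta^{-1}(3M+2H_s)\bigr)H_s\,ds .
\]
The function $\Lambda$ is continuous, and Gronwall's inequality gives $\Lambda\le\varepsilon<1$ up to the first time at which $\Lambda$ reaches $1$. So there is no such time, and $H\le\varepsilon$. By \eqref{eq:D} and the Cauchy--Schwarz inequality, $\|x_t-y_t\|_1^2\le2\av{x_t+y_t}H_t\le(6M+4)\varepsilon$.
\end{proof}

\subsection{Moment estimates for the mean field equation}
The factor $e^{nT}$ in Lemma~\ref{lem:err} has to be compensated by the smallness of $r_n(T)$. In the following setting this comes from Gaussian tails.

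\begin{setting}\label{set:mf}
Let $\sigma\in(0,\infty)$, $\mu\in\R$, $c\in[1,\infty)$, let $\pi$ be a probability measure on $[1/c,c]$, let $(S,\mathcal S,\nu)$ be the product of $\pi$ and countably many standard normal distributions, with coordinates $\xi,Z_1,Z_2,\dots$, let $(\mathbf e_k)_{k\in\N}$ be an orthonormal basis of $L^2(\nu)$, let $U$ be the linear isometry of $L^2(\nu)$ with $U\mathbf e_k=Z_k$ for all $k$, and let $Bv=\sigma Uv+\mu\av{v}$ for all $v\in L^2(\nu)$.
\end{setting}

Under $\nu$, the family $(Uv)_{v\in L^2(\nu)}$ is centered Gaussian, is independent of $\xi$, and has covariances $\av{Uu,Uv}=\av{u,v}$. If $\nu(v\ne0)\le\delta$, then H\"older's inequality gives $\av{v,Bv}\le(\sigma(3\delta)^{1/4}+|\mu|\delta)\|v\|^2$. So Setting~\ref{set:gen} holds for suitable $b,\delta$, and we use its terminology. If $x$ is a solution, then $\eta_t=Ux_t$ is a centered Gaussian process which is independent of $x_0$, and
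\begin{equation}\label{eq:DMFT}
\partial_tx_t=x_t\bigl(1-x_t+\mu\av{x_t}+\sigma\eta_t\bigr),\qquad\av{\eta_s\eta_t}=\av{x_sx_t}.
\end{equation}
This is the dynamical mean field equation of \cite{Galla,RBBC} for independent interactions.

\begin{lemma}[Moment estimates]\label{lem:mom}
Assume Setting~\ref{set:mf}, let $T\in(0,\infty]$, let $x$ be a solution on $[0,T)$, and let $m_t=\av{x_t}$. Then
\begin{enumerate}[(i)]
\item\label{it:p} there is $C$, depending only on $\sigma,\mu$, such that for all $p\in\{2,4\}$, $n\ge c$, $0\le s\le t$
\[
\|y^n_t\|_p^p\le e^{-(t-s)}\|y^n_s\|_p^p+C\int_s^te^{-(t-r)}\bigl(1+\|y^n_{\lfloor r\rfloor_n}\|\bigr)^{p+1}dr ,
\]
\item\label{it:m} for almost all $t<T$ it holds that $m_t'\le m_t-\frac14\|x_t\|^2+\bigl(\mu+2\sigma^2(\ln(2\sigma^2))^+\bigr)m_t^2$, and
\item\label{it:b} if $\sup_{t<T}m_t<\infty$, then $\sup_{t<T}\|x_t\|_4<\infty$ and $t\mapsto x_t\in L^2(\nu)$ is uniformly continuous.
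\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:mom}]
For all $y>0$, $a\in\R$, $p\ge1$ we have
\[
py^p(1-y+a)\le-y^p+py^p(2+|a|-y)\le-y^p+p(2+|a|)^{p+1}.
\]
Since $Bv$ is Gaussian, $\av{(2+|Bv|)^{p+1}}\le C(1+\|v\|)^{p+1}$. This proves \eqref{it:p}. It also proves the same inequality for $x$, with $\|x_r\|$ under the integral.

Next, let $a\ge0$ satisfy $a^2=2(\ln(2\sigma^2))^+$. The function $Z=Ux_t/\|x_t\|$ is standard normal, so $\|(Z-a)^+\|^2\le\frac12e^{-a^2/2}\le1/(4\sigma^2)$. This and $x_t\ge0$ give
\[
\sigma\av{x_t,Ux_t}\le\sigma\|x_t\|\bigl(am_t+\av{x_t,(Z-a)^+}\bigr)\le\sigma am_t\|x_t\|+\tfrac12\|x_t\|^2\le\tfrac34\|x_t\|^2+\sigma^2a^2m_t^2 .
\]
Inserting this into $m_t'=m_t-\|x_t\|^2+\mu m_t^2+\sigma\av{x_t,Ux_t}$ proves \eqref{it:m}.

Finally, assume that $m$ is bounded and let $q_t=1+\|x_t\|^2$. By \eqref{it:m}, the integrals of $q$ over intervals of length at most $1$ are bounded by a constant $C'\ge q_0$. So for every $t<T$ there is $s\in[(t-1)^+,t]$ with $q_s\le C'$. The inequality \eqref{it:p} for $x$ with $p=2$ and Gronwall's inequality give $q_t\le q_s\exp(C''\int_s^t\sqrt{q_r}\,dr)$ with a constant $C''$. Thus $q$ is bounded, and the case $p=4$ shows that $\|x_t\|_4$ is bounded. Moreover, $\|\partial_tx_t\|_1\le\|x_t\|\,\|1-x_t+Bx_t\|$ is bounded. The interpolation inequality
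\begin{equation}\label{eq:interp}
\|v\|\le\|v\|_1^{1/3}\|v\|_4^{2/3}
\end{equation}
now yields \eqref{it:b}.
\end{proof}

\begin{lemma}[Existence and uniqueness]\label{lem:ex}
Assume Setting~\ref{set:mf}. Then there are $T^*\in(0,\infty]$ and a solution $x$ on $[0,T^*)$ such that
\begin{enumerate}[(i)]
\item for every $T<T^*$ the function $x$ is the only solution on $[0,T]$, $\lim_n\sup_{t\le T}\|x_t-y^n_t\|=0$, and there are $C,\alpha>0$ with $r_n(T)\le Ch_n^\alpha$ for all large $n$, and
\item if $T^*<\infty$, then $\sup_{t<T^*}\av{x_t}=\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:ex}]
By Lemma~\ref{lem:mom}\eqref{it:p} with $p=2$, for every $M$ there is $\vartheta(M)>0$ such that for all $n$ and $T\ge0$
\begin{equation}\label{eq:extend}
\sup_{t\le T}\|y^n_t\|\le M\quad\Longrightarrow\quad\sup_{t\le T+\vartheta(M)}\|y^n_t\|\le M+1 .
\end{equation}
Hence $T^*=\sup\{T\colon\limsup_n\sup_{t\le T}\|y^n_t\|<\infty\}$ is positive. Let $T<T^*$. For large $n$ and $t\le T$ the functions $By^n_t$ are Gaussian with bounded means and variances. Therefore $r_n(T)\le Ce^{-\alpha n^2}$ for some $C,\alpha>0$.

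Lemma~\ref{lem:err}, applied to the trajectory $y^{n+1}$, now shows for large $n$ that $\sup_{t\le T}\|y^{n+1}_t-y^n_t\|_1\le C'e^{nT/2-\alpha n^2}$. This is summable. Lemma~\ref{lem:mom}\eqref{it:p} with $p=4$ and \eqref{eq:interp} then imply that $(y^n)$ converges in $C([0,T],L^2(\nu))$ to some $\tilde x$. Let $x_t=\xi\exp(\int_0^t(1-\tilde x_s+B\tilde x_s)\,ds)$. Since $\rho^n\to0$, we have $\ln y^n_t\to\ln x_t$ in $L^2(\nu)$. So $x_t=\tilde x_t$ a.e., and $x$ is a solution. By Lemma~\ref{lem:err}, every solution on $[0,T]$ is the limit of $(y^n)$. This proves (i).

Suppose that $T^*<\infty$ and that $\av{x_t}$ is bounded on $[0,T^*)$. By Lemma~\ref{lem:mom}\eqref{it:b} there is $M$ with $\sup_{t<T^*}\|x_t\|\le M-1$. Choose $T<T^*$ with $T+\vartheta(M)>T^*$. Then (i) and \eqref{eq:extend} contradict the definition of $T^*$.
\end{proof}

\section{Convergence to the mean field equation}\label{sec:mf}
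Throughout this section we work under the hypotheses of Theorem~\ref{thm:intro} and in Setting~\ref{set:mf}, with $\pi$ the law of $\xi_1$. Let $A_d=d^{-1/2}(G_{ij})_{i,j\le d}$, $B_dv=\sigma A_dv+\mu\av{v}$, and $\xi^d=(\xi_1,\dots,\xi_d)$. Let $Y^{d,n}$ be the scheme \eqref{eq:scheme} for $B_d$ and $\xi^d$. The symbols $y^n$, $r_n$, $x$, $T^*$ refer to Setting~\ref{set:mf} and Lemma~\ref{lem:ex}.

\begin{lemma}[Sparse vectors]\label{lem:matrix}
There are $b\ge1$ and $\delta\in(0,1)$ such that w.h.p.\ the operators $A_d$ and $B_d$ have norm at most $b$ and $B_d$ satisfies \eqref{eq:sparse}.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:matrix}]
By \cite[Theorem~4.4.5]{Ver} there is $K$, depending only on the law of $G_{11}$, such that for all $k\in\N$, $s>0$ every fixed $k\times k$ submatrix of $(G_{ij})$ has operator norm at most $K(2\sqrt k+s)$ with probability at least $1-2e^{-s^2}$. The choice $k=d$, $s=\sqrt d$ gives the norm bounds. Next, let $k=\lfloor\delta d\rfloor$ and $s^2=2\delta d\ln(e/\delta)$. There are at most $e^{s^2/2}$ subsets of $\{1,\dots,d\}$ of size $k$. Hence w.h.p.\ all $v$ with at most $\delta d$ nonzero entries satisfy
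\[
\av{v,B_dv}\le\Bigl(\sigma K\bigl(2\sqrt\delta+\sqrt{2\delta\ln(e/\delta)}\bigr)+|\mu|\delta\Bigr)\|v\|^2 .
\]
It remains to choose $\delta$ small.
\end{proof}

The next lemma is a form of state evolution; cf.\ \cite{Bol,BM}. We include a leave-one-out proof, which is a standard technique in this area; cf., e.g., \cite{BHX}.

\begin{lemma}[Finitely many steps]\label{lem:SE}
Let $J\in\N_0$, for $0\le k\le J$ let $\Phi_k\colon\R\times(\R^2)^k\to\R$ be bounded and Lipschitz continuous, and define $v^d_k\in\R^d$ and $v_k\in L^2(\nu)$ pointwise by
\[
v^d_k=\Phi_k\bigl(\xi^d,(A_dv^d_j,\av{v^d_j})_{j<k}\bigr)\qquad\text{and}\qquad v_k=\Phi_k\bigl(\xi,(Uv_j,\av{v_j})_{j<k}\bigr).
\]
Then for every continuous $\psi\colon\R^{2J+2}\to\R$ of at most quadratic growth it holds in probability that
\[
\lim_{d\to\infty}\bigl\langle\psi\bigl((v^d_k,A_dv^d_k)_{k\le J}\bigr)\bigr\rangle=\bigl\langle\psi\bigl((v_k,Uv_k)_{k\le J}\bigr)\bigr\rangle .
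\]
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:SE}]
We show by induction on $k\le J+1$ that the empirical law of $(\xi^d,(A_dv^d_j)_{j<k})$ converges weakly in probability to the law of $(\xi,(Uv_j)_{j<k})$. For $k=0$ this is the law of large numbers. Assume it for some $k\le J$. Since the $\Phi_j$ are bounded and Lipschitz, it follows successively for $j,l\le k$ that
\begin{equation}\label{eq:gram}
\av{v^d_j}\to\av{v_j}\qquad\text{and}\qquad\av{v^d_j,v^d_l}\to\av{v_j,v_l}\qquad\text{in probability.}
\end{equation}

Let $R$ bound all $|\Phi_j|$ and let $Q=[-R,R]^{2(k+1)}$. For $a\in Q$ define $u_0(a),\dots,u_k(a)\in\R^d$ by the recursion for $v^d_j$, except that the first two coordinates of these vectors are prescribed by $a$. Then $v^d_j=u_j(a^*)$ for a random $a^*\in Q$. Each $u_j(a)$ is measurable with respect to the $\sigma$-algebra $\mathcal G$ generated by the variables $\xi_i$, $G_{il}$ with $i\ge3$. Let $\mathcal E\in\mathcal G$ be the event that rows $3,\dots,d$ of $A_d$ form a matrix of norm at most $b$. By Lemma~\ref{lem:matrix}, $\P(\mathcal E)\to1$. On $\mathcal E$, induction on $j$ shows that $u_j$ is Lipschitz with respect to the Euclidean norms, that is,
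\begin{equation}\label{eq:Lip}
\sqrt d\,\|u_j(a)-u_j(a')\|\le C|a-a'|,
\end{equation}
with $C$ independent of $d$.

For $i\in\{1,2\}$ let $\theta_{ij}(a)=(A_d(u_j(a)-u_j(0)))_i$. On $\mathcal E$, \eqref{eq:Lip} has two consequences. First, $\E[\theta_{ij}(a)^2\,|\,\mathcal G]=O(1/d)$ for each $a$. Second, the Lipschitz constant of $\theta_{ij}$ is at most $C$ times the Euclidean norm of row $i$ of $A_d$, and this norm has a bounded fourth moment. Covering $Q$ by finite nets thus gives $\sup_Q|\theta_{ij}|\to0$ in probability. Hence $(A_dv^d_j)_i-(A_du_j(0))_i\to0$ in probability.

The vectors $u_j(0)$ have entries in $[-R,R]$, and by \eqref{eq:gram} and \eqref{eq:Lip} we have $\av{u_j(0),u_l(0)}\to\av{v_j,v_l}$ in probability. Lyapunov's central limit theorem, applied conditionally on $\mathcal G$, shows that $(\xi_i,((A_dv^d_j)_i)_{j\le k})$, $i\in\{1,2\}$, converge jointly in law to two independent copies of $(\xi,(Uv_j)_{j\le k})$. The coordinates are exchangeable. So the empirical average of any bounded continuous function has the correct limiting mean and vanishing variance. This completes the induction and proves the lemma for bounded $\psi$.

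The same decomposition shows that $\E[\1_{\mathcal E}(A_dv^d_j)_1^4]$ is bounded in $d$. The event $\mathcal E'$ that $A_d$ has norm at most $b$ is contained in $\mathcal E$ and is invariant under permutations. Hence $\E[\1_{\mathcal E'}\|A_dv^d_j\|_4^4]$ is bounded in $d$, which allows quadratic growth of $\psi$.
\end{proof}

\begin{theorem}[Mean field limit]\label{thm:mf}
Let $T<T^*$. Then
\begin{enumerate}[(i)]
\item\label{it:unif} there are $C,\alpha,M>0$ such that for every sufficiently large $n$ w.h.p.
\[
\tau_d>T,\qquad\sup_{t\le T}\|X^d_t\|_1\le M,\qquad\text{and}\qquad\sup_{t\le T}\|X^d_t-Y^{d,n}_t\|_1\le Ch_n^{\alpha},
\]
\item\label{it:fdd} for all $\ell\in\N$, $t_1,\dots,t_\ell\in[0,T]$ and all Lipschitz functions $\psi\colon\R^\ell\to\R$ it holds in probability that
\[
\lim_{d\to\infty}\frac1d\sum_{i=1}^d\psi(X^d_{t_1,i},\dots,X^d_{t_\ell,i})=\av{\psi(x_{t_1},\dots,x_{t_\ell})}.
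\]
\end{enumerate}
\end{theorem}
\begin{proof}[Proof of Theorem~\ref{thm:mf}]
Fix $n$. The solution of a logistic equation at a given time is a smooth function of its initial value in $[0,n+1]$ and of the frozen field in $[-n,n]$. So the values of the scheme at the grid points in $[0,T]$ and at finitely many further times obey a recursion as in Lemma~\ref{lem:SE}.

Choose $b,\delta$ which are valid both in Lemma~\ref{lem:matrix} and in Setting~\ref{set:mf}. By Lemma~\ref{lem:ex} there are $M,C',\alpha'>0$ such that $\sup_{t\le T}\av{y^n_t}\le M-3$ and $r_n(T)\le C'h_n^{\alpha'}$ for all large $n$. For each large $n$, Lemma~\ref{lem:SE} and \eqref{eq:ybounds} then show that w.h.p.\ $\sup_{t\le T}\av{Y^{d,n}_t}\le M-1$ and the analogue of $r_n(T)$ for $Y^{d,n}$ is at most $2C'h_n^{\alpha'}$. On the intersection of this event with that of Lemma~\ref{lem:matrix}, Lemma~\ref{lem:err} gives for all $t\le T$ with $t<\tau_d$ that
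\[
\|X^d_t-Y^{d,n}_t\|_1\le C''e^{nT/2}h_n^{\alpha'}\le Ch_n^{\alpha'/2},
\]
where $C'',C$ depend neither on $d$ nor on $n$. For large $n$ this implies $\|X^d_t\|_1\le M$, and therefore $\tau_d>T$. This proves \eqref{it:unif}.

For \eqref{it:fdd}, replace $X^d$ by $Y^{d,n}$ using \eqref{it:unif}, let $d\to\infty$ using Lemma~\ref{lem:SE}, and let $n\to\infty$ using Lemma~\ref{lem:ex}.
\end{proof}

\section{Long-time analysis of the mean field equation}\label{sec:long}
Throughout this section we assume Setting~\ref{set:mf}, let $x,T^*$ be as in Lemma~\ref{lem:ex}, let $\Delta,w$ be as in \eqref{eq:Delta}, and let $\phi=\P(\Delta+Z>0)$. Gaussian integration by parts gives $\E[((\Delta+Z)^+)^2]=\Delta w+\phi$. Hence
\begin{equation}\label{eq:phi}
1-\sigma^2\phi=\sigma^2\Delta w ,
\end{equation}
and by \eqref{eq:Delta} this number has the sign of $\sqrt2-\sigma$. The condition $\sigma^2\phi<1$ is the linear stability criterion of \cite{OD,Bunin}. We show that it governs the nonlinear dynamics.

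\subsection{Convergence to equilibrium}

\begin{lemma}[A Gaussian inequality]\label{lem:gauss}
Let $(\eta,\zeta)$ be jointly Gaussian under $\nu$, with $\av{\eta}\ge0$, $\av{\zeta}=0$, and $\eta$ not constant. Then
\[
\bigl\langle((\eta+\zeta)^+)^2-(\eta^+)^2-2\eta^+\zeta\bigr\rangle\le\nu(\eta>0)\,\|\zeta\|^2 .
\]
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
Let $g=\av{\eta}$, let $s$ be the variance of $\eta$, and let $F(r)=\E[((g+\sqrt rZ)^+)^2]$ for $r\ge0$. Gaussian integration by parts gives $F'(r)=\P(g+\sqrt rZ>0)$ and $\av{\eta^+,\zeta}=F'(s)\av{\eta,\zeta}$. Since $g\ge0$, the function $F$ is concave. The left-hand side therefore equals
\[
F\bigl(s+2\av{\eta,\zeta}+\|\zeta\|^2\bigr)-F(s)-2F'(s)\av{\eta,\zeta}\le F'(s)\|\zeta\|^2 .\qedhere
\]
\end{proof}

The first part of the next lemma constructs the equilibrium by a cavity iteration; cf.\ \cite{Bol,GHN}. The second part replaces the spectral condition of the classical stability argument.

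\begin{lemma}[Equilibrium]\label{lem:eq}
Let $\sigma\le\sqrt2$, $\Sigma=\{v\in L^2(\nu)\colon\sigma\|v\|=1\}$, and $\Psi(v)=(\Delta+\sigma Uv)^+$. Then
\begin{enumerate}[(i)]
\item there is $z\in\Sigma$ with $\Psi(z)=z$, $\av{z}=w$, and $\lim_k\sup_{v\in\Sigma}\|\Psi^k(v)-z\|=0$, and
\item for all $\lambda>0$ and all nonnegative $v\in L^2(\nu)$ it holds that
\begin{equation}\label{eq:key}
2\av{v-\lambda z,\lambda\Delta-v+\sigma Uv}\le-(1-\sigma^2\phi)\|v-\lambda z\|^2-\|v-(\lambda\Delta+\sigma Uv)^+\|^2 .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:eq}]
For $v\in\Sigma$ the function $\sigma Uv$ is standard normal. So \eqref{eq:Delta} gives $\Psi(v)\in\Sigma$ and $\av{\Psi(v)}=w$. Let $v,v'\in\Sigma$ be distinct, $\eta=\Delta+\sigma Uv$, and $\eta'=\Delta+\sigma Uv'$. We have
\[
(\eta'^+)^2-(\eta^+)^2-2\eta^+(\eta'-\eta)=(\eta'^+-\eta^+)^2+2\eta^+\eta'^-
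\]
and $\nu(\eta'<0<\eta)>0$. This, $\Delta\ge0$, Lemma~\ref{lem:gauss}, and \eqref{eq:phi} show that $\|\Psi(v)-\Psi(v')\|^2<\sigma^2\phi\|v-v'\|^2\le\|v-v'\|^2$. The law of $(\eta,\eta')$ depends only on $\|v-v'\|$. Hence $\|\Psi(v)-\Psi(v')\|=\omega(\|v-v'\|)$ for a continuous self-map $\omega$ of $[0,2/\sigma]$ with $\omega(0)=0$ and $\omega(r)<r$ for $r>0$. The iterates of $\omega$ decrease pointwise to $0$, and the convergence is uniform by Dini's theorem. So the nested sets $\Psi^k(\Sigma)$ have diameters tending to $0$. The common point $z$ of their closures has the properties in (i).

For (ii) let $u=v-\lambda z$, $\eta=\lambda(\Delta+\sigma Uz)$, $\zeta=\sigma Uu$, and $\eta'=\eta+\zeta=\lambda\Delta+\sigma Uv$. Then $\eta^+=\lambda z$ and $\nu(\eta>0)=\phi$. Using $u=v-\eta^+$ and $v\eta'\le v\eta'^+$ we obtain pointwise
\begin{align*}
2u(\eta'-v)+u^2&=2v\eta'-v^2-(\eta^+)^2-2\eta^+\zeta\\
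&\le(\eta'^+)^2-(\eta^+)^2-2\eta^+\zeta-(v-\eta'^+)^2 .
\end{align*}
Integrating this and applying Lemma~\ref{lem:gauss} with $\|\zeta\|=\sigma\|u\|$ proves \eqref{eq:key}.
\end{proof}

\begin{proposition}\label{prop:conv}
Let $\sigma\le\sqrt2$, $\mu<\Delta/w$, $\lambda=1/(\Delta-\mu w)$, and let $z$ be as in Lemma~\ref{lem:eq}. Then $T^*=\infty$ and $\lim_{t\to\infty}\|x_t-\lambda z\|=0$.
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:conv}]
Let $m_t=\av{x_t}$ and $\Gamma_t=1-x_t+Bx_t$.

First, assume that $\mu\le0$ and let $u_t=x_t-\lambda z$. Since $1+\mu\lambda w=\lambda\Delta$, we have $\Gamma_t=\lambda\Delta-x_t+\sigma Ux_t+\mu\av{u_t}$. Moreover, $\partial_tD(x_t,\lambda z)=u_t\Gamma_t$ and $\av{D(\xi,\lambda z)}<\infty$. So \eqref{eq:key} gives for all $t<T^*$ that
\[
2\av{D(x_t,\lambda z)}+\int_0^t\Bigl[(1-\sigma^2\phi)\|u_s\|^2+\|x_s-(\lambda\Delta+\sigma Ux_s)^+\|^2+2|\mu|\av{u_s}^2\Bigr]ds\le2\av{D(\xi,\lambda z)} .
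\]
This and \eqref{eq:D} show that $m$ is bounded. Lemma~\ref{lem:ex} gives $T^*=\infty$. By Lemma~\ref{lem:mom}\eqref{it:b} the nonnegative integrand is uniformly continuous, so it tends to $0$. If $\sigma<\sqrt2$, then \eqref{eq:phi} yields $\|u_t\|\to0$.

If $\sigma=\sqrt2$, then $\Delta=0$ and $\mu<0$, and we obtain $\|x_t-\Psi(x_t)\|\to0$ and $m_t\to\lambda w$. In this case $\Psi$ is positively homogeneous and Lipschitz, and $\av{\Psi(x_t)}=\sigma\|x_t\|w$. Hence $\sigma\|x_t\|\to\lambda$, and $\|x_t-\Psi^k(x_t)\|\to0$ for every $k$. Consequently
\[
\limsup_{t\to\infty}\|x_t-\lambda z\|\le\lambda\sup_{v\in\Sigma}\|\Psi^k(v)-z\|,
\]
and the right-hand side tends to $0$ as $k\to\infty$.

Second, assume that $\mu>0$. Then $\Delta>0$. Let
\[
\lambda_t=\frac{1+\mu m_t}{\Delta}\qquad\text{and}\qquad H_t=\frac\Delta\mu\ln(1+\mu m_t)-\av{z,\ln x_t}.
\]
Since $\Gamma_t=\lambda_t\Delta-x_t+\sigma Ux_t$, inequality \eqref{eq:key} gives for almost all $t<T^*$ that
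\[
H_t'=\lambda_t^{-1}\av{x_t-\lambda_tz,\Gamma_t}\le-\frac{1-\sigma^2\phi}{2\lambda_t}\|x_t-\lambda_tz\|^2 .
\]
By Jensen's inequality, $H_t\ge\frac\Delta\mu\ln(1+\mu m_t)-w\ln(m_t/w)-\av{z\ln z}$. Because $\Delta/\mu>w$, this function of $m_t\in(0,\infty)$ is bounded below and tends to infinity as $m_t\to\infty$. So $m$ is bounded, $T^*=\infty$, and $\int_0^\infty\|x_t-\lambda_tz\|^2dt<\infty$. Uniform continuity again yields $\|x_t-\lambda_tz\|\to0$. In particular $m_t-\lambda_tw\to0$. Together with $\lambda_t\Delta=1+\mu m_t$ this gives $\lambda_t\to\lambda$.
\end{proof}

\subsection{Absence of convergence}
For $\sigma>\sqrt2$ it is not enough that equilibria are linearly unstable, because a solution might lie on a stable manifold. The next proof excludes this by looking at the accumulated deviation from the limit.

\begin{proposition}\label{prop:nonconv}
Assume that $T^*=\infty$ and that $x_t$ converges in $L^1(\nu)$ as $t\to\infty$. Then $\sigma\le\sqrt2$ and $\mu<\Delta/w$.
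\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:nonconv}]
Let $x^*$ be the limit. By Lemma~\ref{lem:mom}\eqref{it:b} and \eqref{eq:interp} the convergence holds in $L^2(\nu)$. So \eqref{eq:traj} gives $t^{-1}\ln x_t\to1-x^*+Bx^*$ in $L^2(\nu)$. This limit is nonpositive because $\ln x_t\le x_t$, and it vanishes on $E=\{x^*>0\}$. Hence
\[
x^*=(1+Bx^*)^+ .
\]
In particular $x^*\ne0$. Let $u=x^*/\|x^*\|$, $\lambda=\sigma\|x^*\|$, and $\Delta'=(1+\mu\av{x^*})/\lambda$. Then $x^*=\lambda(\Delta'+Uu)^+$ and $Uu$ is standard normal. Taking norms gives $\Delta'=\Delta$, so $\nu(E)=\phi$. Taking means gives $\lambda\Delta=1+\mu\lambda w$, so $\mu<\Delta/w$.

Suppose now that $\sigma>\sqrt2$. Then $\sigma^2\phi>1$ by \eqref{eq:phi}. Let $I_t=\int_0^t(x_s-x^*)\,ds$ and $N_t=\max\{1,\|I_t\|\}$, and write
\[
I_t/N_t=\alpha_tu+v_t\qquad\text{with }\alpha_t\in\R\text{ and }\av{u,v_t}=0 .
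\]
Along some sequence $t\to\infty$ we have $\alpha_t\to\alpha$, $\|v_t\|\to\beta$, $\av{v_t}\to\theta$, and $1/N_t\to\iota$. On $E$ it holds that $Bu=u-1/\|x^*\|$, and \eqref{eq:traj} reads $\ln(x_t/\xi)=BI_t-I_t$. Therefore
\[
v_t=\sigma Uv_t+\mu\av{v_t}-\frac{\alpha_t}{\|x^*\|}-\frac{\ln(x_t/\xi)}{N_t}\qquad\text{on }E.
\]
Let $f=\mu\theta-\alpha/\|x^*\|-\iota\ln(x^*/\xi)$ on $E$ and $f=0$ elsewhere. Then $\1_Ev_t-\sigma\1_EUv_t\to f$ in probability along the sequence.

Both $f$ and $\1_E$ are functions of $(\xi,Uu)$. Since $\av{u,v_t}=0$, the centered Gaussian variable $Uv_t$ is independent of $(\xi,Uu)$. So $\1_Ev_t$ converges in law to $f+\sigma\beta\1_EZ'$, where $Z'$ is an independent standard normal variable. Fatou's lemma gives
\[
\beta^2\ge\liminf\|\1_Ev_t\|^2\ge\|f\|^2+\sigma^2\phi\beta^2 .
\]
Hence $\beta=0$ and $f=0$. Since $|\theta|\le\beta$, it follows that $\alpha/\|x^*\|+\iota\ln(x^*/\xi)=0$ on $E$. As $x^*$ is unbounded and $\xi\le c$, this forces $\iota=0$ and then $\alpha=0$. But $\iota=0$ means that eventually $\|I_t/N_t\|=1$, so $\alpha^2+\beta^2=1$. This contradiction proves the proposition.
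\end{proof}

\subsection{The phase diagram}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Let $\pi$ be the law of $\xi_1$. First, assume \eqref{it:rel}. If $T^*$ were finite, then Lemma~\ref{lem:ex} and Theorem~\ref{thm:mf}\eqref{it:fdd} would contradict the first part of \eqref{it:rel} with $T=T^*$. So $T^*=\infty$. Theorem~\ref{thm:mf}\eqref{it:fdd} gives $\|X^d_t-X^d_s\|_1\to\|x_t-x_s\|_1$ in probability. Thus $(x_t)$ is Cauchy in $L^1(\nu)$ as $t\to\infty$, and Proposition~\ref{prop:nonconv} yields \eqref{it:par}.

Conversely, assume \eqref{it:par} and let $\varepsilon>0$. Proposition~\ref{prop:conv} gives $T^*=\infty$ and $t_0$ with $\|x_t-\lambda z\|\le\varepsilon/4$ for all $t\ge t_0$. The first part of \eqref{it:rel} follows from Theorem~\ref{thm:mf}\eqref{it:unif}. The second inequality in \eqref{eq:limit} follows from Theorem~\ref{thm:mf}\eqref{it:fdd}, because $z$ has the law of $(\Delta+Z)^+$.

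For $R>0$ let $v^d_0=1/\sigma$, $v_0=1/\sigma$, and
\[
v^d_{k+1}=\min\{R,(\Delta+\sigma A_dv^d_k)^+\},\qquad v_{k+1}=\min\{R,(\Delta+\sigma Uv_k)^+\}.
\]
For fixed $k$ we have $v_k\to\Psi^k(v_0)$ in $L^2(\nu)$ as $R\to\infty$. By Lemma~\ref{lem:eq} we can thus choose $k,R$ with $\lambda\|v_k-z\|\le\varepsilon/4$. The law of $(v_k,\Psi^j(v_0))$ does not depend on $\pi$ for any $j$, so neither does this choice. Let $V^d=\lambda v^d_k$. For $t\ge t_0$, apply Lemma~\ref{lem:SE} to this recursion followed by that of the scheme. It shows that $\|Y^{d,n}_t-V^d\|_1\to\|y^n_t-\lambda v_k\|_1$ in probability. For large $n$ this limit is at most $3\varepsilon/4$, and Theorem~\ref{thm:mf}\eqref{it:unif} gives $\|X^d_t-V^d\|_1\le\varepsilon$ w.h.p. This proves \eqref{eq:limit}, and the triangle inequality gives the second part of \eqref{it:rel}.
\end{proof}

We close by showing that above the threshold relaxation can fail without any divergence of the abundances.

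\begin{example}\label{ex}
Assume the hypotheses of Theorem~\ref{thm:intro} with $\sigma>\sqrt2$ and $\mu\le-2\sigma^2\ln(2\sigma^2)$. By Lemma~\ref{lem:mom}\eqref{it:m}, the mean $m_t=\av{x_t}$ satisfies $m_t'\le m_t-m_t^2/4$. So $m_t\le\max\{c,4\}$, and Lemma~\ref{lem:ex} gives $T^*=\infty$. By Theorem~\ref{thm:mf}, for every $t$ w.h.p.\ $\tau_d>t$ and $\|X^d_t\|_1\le\max\{c,4\}+1$. On the other hand, Proposition~\ref{prop:nonconv} shows that $(x_t)$ is not Cauchy in $L^1(\nu)$. Hence there is $\varepsilon>0$ such that for arbitrarily large times $s<t$ w.h.p.
\[
\frac1d\sum_{i=1}^d|X^d_{t,i}-X^d_{s,i}|\ge\varepsilon .
\]
\end{example}

\end{document}
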